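\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Qb}{\bar{\mathbf Q}}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\oplus}
\newcommand{\lra}{\longrightarrow}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\CM}{\mathcal M}
\newcommand{\Un}{\mathrm{Un}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alb}{Alb}
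\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The Beilinson conjecture and finiteness of motives]
{The Beilinson conjecture and finiteness of motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study consequences of the Beilinson conjecture that Abel-Jacobi maps are
injective over number fields. We work in all dimensions, and assume neither
the Hodge conjecture nor the standard conjectures. We prove that the Beilinson
conjecture implies the Schur finiteness of every geometric motive over every
field. Moreover, over finite fields it implies the Kimura-O'Sullivan conjecture
and the Lefschetz standard conjecture. In particular, it implies its own
analogue for zero-cycles over global function fields, and the Bass-Tate
conjecture in positive characteristic.
\end{abstract}
\maketitle

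\section{Introduction}

All Chow groups in this paper have rational coefficients. The following
conjecture is the arithmetic part of the Bloch-Beilinson picture of algebraic
cycles.

\begin{conj}[Beilinson, \cite{Be}]\label{Bei}
For every nonsingular projective variety $X$ over $\Qb$ and every $r$, the
Abel-Jacobi map $\CH^r(X)_{\hom}\to J^r(X_{\CC})\ot\Q$ is injective.
\end{conj}

A cycle over $\CC$ can be spread out to a cycle over $\Qb$, so the conjecture
has consequences over larger fields. M.~Asakura \cite{As} used his higher
Abel-Jacobi maps to deduce the Bloch conjecture for surfaces with $p_g=0$ from
the case $r=2$, together with a hypothesis on the Galois invariance of the
Abel-Jacobi kernel. M.~Saito \cite{Sa} removed the second hypothesis. (An
unconditional proof of the Bloch conjecture has since been announced in
\cite{OAI}. We do not use it.)

This method has two limitations. The spread of a cycle lives on an open variety,
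and it has to be extended to a homologically trivial cycle on a
compactification. In general codimension, Saito \cite{Sa} and Green-Griffiths
\cite{GG} assume forms of the Hodge conjecture at this point. Also, the method
gives no information in positive characteristic.

The aim of this paper is to obtain finiteness theorems for motives of every
dimension and every characteristic from Conjecture~\ref{Bei} alone. A motive $M$
is called \emph{Schur finite} if it is killed by the Schur functor $S_\lambda$ of
some partition $\lambda$ (\cite{De2}, \cite{Ma}). Our first main result is the
following.

\begin{thm}[Theorem~\ref{schur}]\label{intro1}
Conjecture~\ref{Bei} implies that every geometric Voevodsky motive with rational
coefficients, over any field, is Schur finite.
\end{thm}

For a nonsingular projective variety $X$, this says that for some $m$ the graphs
of the $m!$ permutations of $X^m$ are linearly dependent modulo rational
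equivalence. J.~Ayoub \cite{Ay} deduced Schur finiteness in characteristic $0$
from a different conjecture, the conservativity of motivic nearby cycles.

Over finite fields we obtain more.

\begin{thm}[Theorem~\ref{finite}]\label{intro2}
Assume Conjecture~\ref{Bei}. Then every nonsingular projective variety over a
finite field has a finite-dimensional Chow motive in the sense of Kimura and
O'Sullivan, and satisfies the Lefschetz standard conjecture.
\end{thm}

The variety is not required to lift to characteristic $0$. Arguments with the
Frobenius endomorphism, which go back to C.~Soul\'e \cite{So}, T.~Geisser
\cite{Ge} and B.~Kahn \cite{Ka}, then give the following.

\begin{cor}[\S\ref{appl}]\label{intro3}
Assume Conjecture~\ref{Bei}.
\begin{enumerate}
\item Let $X$ be a nonsingular projective geometrically connected variety over a
global field $K$ of positive characteristic. Then
$\CH_0(X)_{\deg=0}\to\Alb(X)(K)\ot\Q$ is injective.
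\item \textup{(Parshin's conjecture for surfaces.)} For every nonsingular
projective surface $X$ over a finite field, $K_m(X)$ is torsion for all $m>0$.
\item \textup{(The Bass-Tate conjecture \cite{BT} in characteristic $p$.)} For
every field $K$ of transcendence degree $d$ over $\FF_p$, the Milnor group
$K_r^M(K)$ is torsion for all $r>d$.
\end{enumerate}
\end{cor}

Statement (1) is the function field form of Conjecture~\ref{Bei} for zero-cycles
(cf.\ \cite{Br}). We stress that these results are implications. We prove no case
of Conjecture~\ref{Bei} itself, and in characteristic $0$ we obtain Schur
finiteness but not finite-dimensionality (Remark~\ref{limit}).

\medskip

Let us describe the proofs. For Theorem~\ref{intro1} we spread a motive $M$ over
a variety $U/\Qb$, but we construct no cycles on the boundary. We show by
induction on $\dim U$ that, for large $\lambda$, the motive $S_\lambda M$ has no
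boundary at all. Its endomorphisms are then computed by a \emph{pure} motive over
$\Qb$, to which the conjecture applies. The main tool is a K\"unneth formula at
the boundary. Its proof adapts Deligne's global-to-local argument \cite{De3}, and
uses nodal fibrations as in Orgogozo \cite{Or}. Closely related statements for
rigid analytic motives are due to Ayoub-Gallauer-Vezzani \cite{AGV} and
Binda-Gallauer-Vezzani \cite{BGV}, from whom we take the idea of working with
modules over the boundary algebra.

For Theorem~\ref{intro2} we realize a finite cover of an arbitrary variety as a
component of the reduction of a complete intersection over a number field. The
idea of reaching all motives by degenerating hypersurfaces is Ayoub's \cite{Ay}.
It does not give finite-dimensionality directly, because this property is not
stable under cones. Our degeneration has only two components, and we use the
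Frobenius endomorphism and Deligne's gcd theorem to split its limit motive.

\medskip

The paper is organized as follows. In \S2 we review motives and finiteness
conditions. In \S3 we prove the K\"unneth formula, and in \S4 we construct the
degeneration; these two sections are unconditional. Theorem~\ref{intro1} is
proved in \S5. Theorem~\ref{intro2} and Corollary~\ref{intro3} are proved in \S6.

\medskip
\noindent\textbf{Notation and Conventions}
\begin{enumerate}
\item Varieties are quasi-projective. Schemes are separated, excellent,
noetherian and of finite dimension. An embedding $\Qb\subset\CC$ is fixed.
\item All motives have rational coefficients. A \emph{tensor functor} is a
symmetric monoidal functor.
\item $H^*(-)$ denotes $\ell$-adic cohomology over the algebraic closure, for a
prime $\ell$ invertible in the base field.
\item The \emph{dimension} of a dualizable object is the trace of its identity.
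\end{enumerate}

\section{Motives and finiteness conditions: review}

\subsection{Motives}
Let $\DM(S)$ be the category of Beilinson motives over a scheme $S$ \cite{CD},
regarded as a stable symmetric monoidal $\infty$-category (cf.\ \cite{Ro}). It is
compactly generated, and its compact objects are the constructible motives
$\DM_c(S)$. Over a field these are Voevodsky's geometric motives. For a variety
$f:X\to\Spec k$ we put $h(X)=f_*\one$ and $h_c(X)=f_!\one$, and we write
$\LL=\one(-1)[-2]$. We use the following facts.

\begin{enumerate}
\item[(M1)] There are the six operations, with localization, smooth and proper
base change, the projection formula, and absolute purity for regular schemes.
They preserve constructibility for morphisms of finite type
(\cite{CD} \S\S14, 15).
\item[(M2)] $\DM_c$ takes a filtered limit of schemes with affine transition maps
to the colimit of categories. Pull-back along an \'etale covering, or along a
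field extension, is conservative (\cite{CD} \S14.3).
\item[(M3)] Let $k$ be a perfect field. Then $\DM_c(k)$ has a bounded weight
structure whose heart is the category $\CM(k)$ of Chow motives. For nonsingular
$X$, the motive $h(X)$ has weights $\geq0$ and $h_c(X)$ has weights $\leq0$
(\cite{Bo}, \cite{He}). The weight complex functor
$$w:\DM_c(k)\lra K^b(\CM(k))$$
is an exact tensor functor, and it is the identity on $\CM(k)$ (\cite{Ao}).
\end{enumerate}

\subsection{Finiteness conditions}
\begin{lem}[cf.\ \cite{De2}, \cite{Ma}]\label{schurlem}
Consider objects of a $\Q$-linear, idempotent complete, stable symmetric monoidal
$\infty$-category.
\begin{enumerate}
\item If $S_\lambda M=0$, then $S_\mu M=0$ for all $\mu\supset\lambda$.
\item The Schur finite objects form a thick subcategory.
\item Let $D$ be a variety. If constructible motives over all residue fields of
$D$ are Schur finite, then so is every object of $\DM_c(D)$.
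\end{enumerate}
\end{lem}
\begin{proof}
Statement (1), and stability under sums, summands and shifts, follow from
\cite{De2} \S1. For a cofibre sequence $M'\to M\to M''$, the object $M^{\ot m}$
has a finite $\mathfrak S_m$-equivariant filtration with associated graded
$(M'\op M'')^{\ot m}$. This gives (2). For (3), use (M2) and noetherian induction
to find a finite stratification of $D$ on whose strata $M$ is Schur finite. Then
apply (1) and localization.
\end{proof}

\begin{lem}[cf.\ \cite{AK} \S\S7, 9]\label{CHam}
Let $A$ be an object of a rigid $\Q$-linear tensor category with $\End(\one)=\Q$.
Assume that $\Lambda^{b+1}A=0$ and $\dim A=b$.
\begin{enumerate}
\item Every direct summand of $A$ has dimension $\geq0$.
\item For $u\in\End(A)$ there is a monic $\Phi\in\Q[t]$ of degree $b$ such that
$\Phi(u)=0$, and the $m$-th power sum of the roots of $\Phi$ is $\tr(u^m)$ for all
$m\geq0$.
\end{enumerate}
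\end{lem}
\begin{proof}
A summand of dimension $\delta$ satisfies $\binom{\delta}{b+1}=0$. This gives
(1). For (2), put $\Phi(t)=\sum_i(-1)^i\tr(\Lambda^iu)t^{b-i}$. The assertion on
power sums is Newton's formula. Compose $u^{\ot b}\ot1$ with the antisymmetrizer
of $A^{\ot(b+1)}$, which is zero, and take the trace over the first $b$ factors.
The result is a nonzero multiple of $\Phi(u)$.
\end{proof}

A Chow motive is \emph{finite-dimensional} if it is the sum of a motive killed by
an exterior power and a motive killed by a symmetric power. This property is
stable under sums, summands and tensor products. It holds for curves, and it can
be checked after a finite separable extension of the base field. We also need two
deeper facts.

\begin{enumerate}
\item[(M4)] The numerically trivial endomorphisms of a finite-dimensional motive
form a nilpotent ideal (\cite{Ki}, \cite{AK}). In particular, a finite-dimensional
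motive with zero cohomology is zero.
\item[(M5)] The category of numerical motives is abelian and semi-simple
(\cite{Ja1}).
\end{enumerate}

\subsection{The Beilinson conjecture}
We use Conjecture~\ref{Bei} only through the following well-known consequence.

\begin{lem}\label{phantom}
Assume Conjecture~\ref{Bei}. If $M$ is a Chow motive over $\Qb$ or over a number
field, and $H^*(M)=0$, then $M=0$.
\end{lem}
\begin{proof}
We may work over $\Qb$. Up to a twist, $M$ is the image of a homologically trivial
idempotent correspondence $e$ on a variety $X$. The product of two homologically
trivial cycles has zero Abel-Jacobi class (\cite{EV} \S7). Hence
$p_{12}^*e\cdot p_{23}^*e=0$ on $X^3$. Pushing forward, we get $e=e\circ e=0$.
\end{proof}

\section{A K\"unneth formula at the boundary}

\subsection{}
A \emph{pair} $(S,U)$ consists of a scheme $S$ and an open immersion $j:U\to S$.
Put $A_S=j_*\one$. This is a commutative algebra in $\DM(S)$, and $j_*$ is a lax
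tensor functor from $\DM(U)$ to the category of $A_S$-modules.

\begin{defn}
An object $M$ of $\DM(U)$ is \emph{unipotent} along $S\setminus U$ if
$$
j_*M\ot_{A_S}j_*N\lra j_*(M\ot N)
$$
is an isomorphism for all $N\in\DM(U)$. We write $\Un(S,U)$ for the full
subcategory of such objects.
\end{defn}

It is immediate that $\Un(S,U)$ is thick, contains the Tate objects, and is stable
under tensor products. On $\Un(S,U)$, the functor $j_*$ is a tensor functor to
$A_S$-modules.

A \emph{morphism of pairs} $f:(S',U')\to(S,U)$ is a morphism of finite type
$S'\to S$ which restricts to a morphism $f^\circ:U'\to U$. Let $j'$ be the
inclusion of $U'$. We call $f$ \emph{good} if the natural map
$$
\kappa_f(N):A_{S'}\ot_{f^*A_S}f^*j_*N\lra j'_*f^{\circ*}N
$$
is an isomorphism for all $N\in\DM(U)$.

\begin{lem}\label{good}
\begin{enumerate}
\item A composite of good morphisms is good. A smooth morphism with
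$U'=f^{-1}(U)$ is good. Goodness can be checked on an \'etale covering of $S'$.
\item If $f$ is proper and good, then $f^\circ_*\one\in\Un(S,U)$.
\item The morphism $(\PP^1_S,\mathbf A^1_U)\to(S,U)$ is good.
\item Let $a\in\mathcal O(S)$ be invertible on $U$, and let $Q\subset\PP^2_S$ be
the conic $xy=az^2$. Then $(Q,Q_U)\to(S,U)$ is good.
\end{enumerate}
\end{lem}
\begin{proof}
(1). The map $\kappa_{fg}(N)$ is the composite of an extension of scalars of
$g^*\kappa_f(N)$ with $\kappa_g(f^{\circ*}N)$. This proves the first assertion.
The other two follow from smooth base change and (M2).

(2). For proper $f$, the functor $f_*$ commutes with colimits and satisfies the
projection formula. Computing the relative tensor product by the bar construction,
we identify $f_*\kappa_f(N)$ with the composite
\begin{equation}\label{push}
j_*f^\circ_*\one\ot_{A_S}j_*N\lra j_*(f^\circ_*\one\ot N)\lra
j_*f^\circ_*f^{\circ*}N.
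\end{equation}
If $f$ is good, this composite is an isomorphism. Its restriction to $U$ shows
that $f^\circ_*\one\ot N\to f^\circ_*f^{\circ*}N$ is an isomorphism. So the second
arrow in \eqref{push} is an isomorphism, and hence so is the first.

(3), (4). In both cases $f$ is proper, and $U'$ is isomorphic to $\mathbf A^1_U$
or $\PP^1_U$. Therefore $f^\circ_*\one$ is a sum of Tate objects and
$f^\circ_*f^{\circ*}N=f^\circ_*\one\ot N$. By \eqref{push}, the cone of
$\kappa_f(N)$ is killed by $f_*$.

On the other hand, by (1) this cone is supported on the section at infinity in
case (3), and on $\{x=y=a=0\}$ in case (4). The restriction of $f$ to this
subscheme is a closed immersion, so $f_*$ is conservative on objects supported
there. Thus the cone is zero.
\end{proof}

\subsection{Nodal towers}
A \emph{nodal tower} over $(S,U)$ is a sequence of morphisms of pairs
$$
(S_n,U_n)\lra\cdots\lra(S_0,U_0)=(S,U)
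$$
of the following kind. Each $S_i\to S_{i-1}$ is a projective semi-stable curve
which is smooth over $U_{i-1}$. The open set $U_i$ is obtained from the inverse
image of $U_{i-1}$ by removing finitely many disjoint sections of
$S_i\to S_{i-1}$ contained in the smooth locus. Nodal towers are stable under base
change of pairs.

\begin{lem}\label{tower}
The composite $f:(S_n,U_n)\to(S,U)$ of a nodal tower is good. In particular
$f^\circ_*\one\in\Un(S,U)$.
\end{lem}
\begin{proof}
By Lemma~\ref{good}~(1), we may assume $n=1$ and work \'etale locally. Away from
the sections and the nodes, use Lemma~\ref{good}~(1). Near a section, the pair is
\'etale over the one in Lemma~\ref{good}~(3).

Near a node, after an \'etale base change, $S_1$ has an \'etale neighbourhood which
is \'etale over $\{xy=a\}$ for some function $a$ on the base. After shrinking the
base, its image contains $\{x=y=a=0\}$. Since the curve is smooth over $U$, the
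function $a$ is invertible there, and Lemma~\ref{good}~(4) applies.
\end{proof}

We use de Jong's theorem in the following form (\cite{dJ2} Theorem~5.9). Let
$\mathcal V\to S$ be a surjective morphism of integral projective varieties with
geometrically irreducible generic fibre. Then there are an alteration $S_0\to S$,
a dense open $U_0\subset S_0$, a nodal tower over $(S_0,U_0)$, and an alteration
$S_n\to\mathcal V$ over $S$.

\begin{prop}\label{unip}
Let $\Omega$ be an algebraically closed field of finite transcendence degree $d$
over $\Qb$, and let $X$ be a nonsingular projective variety over $\Omega$. There
are an integral projective variety $S/\Qb$ of dimension $d$ with
$\Qb(S)\subset\Omega$, a nonsingular dense open $U\subset S$, and a smooth
projective model $g:\mathcal X\to U$ of $X$, such that $g_*\one\in\Un(S,U)$.
\end{prop}
\begin{proof}
Consider all pairs $(S,U)$ as in the statement, and all nodal towers over them.
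Let $\mathcal T\subset\DM_c(\Omega)$ be the thick subcategory generated by the
Tate twists of the motives $h(U_n\times_U\Omega)$.

We claim that $h(V)\in\mathcal T$ for every nonsingular connected variety $V$ over
$\Omega$. We argue by induction on $\dim V$, the case of a point being clear. By
the Gysin triangles and the induction hypothesis, the assertion depends only on
the birational class of $V$. Apply de Jong's theorem to a projective model of $V$.
We obtain a tower such that a dense open subset $V'$ of $U_n\times_U\Omega$ is
finite \'etale over a dense open subset $V''$ of $V$. Then $h(V')\in\mathcal T$,
and $h(V'')$ is a direct summand of $h(V')$. This proves the claim.

Thus $h(X)$ lies in the thick subcategory generated by twists of the motives of
finitely many towers $f_1,\dots,f_s$. After base change, these towers and a model
of $X$ are defined over a common pair $(S,U)$. Now $\Spec\Omega$ is the limit of
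connected affine \'etale $U$-schemes. By (M2), after replacing $U$ by one of them,
$g_*\one$ lies in the thick subcategory generated by twists of the
$f^\circ_{i*}\one$. Replace $S$ by a projective compactification of the new $U$
which maps to the old $S$, and pull back the towers. Lemma~\ref{tower} finishes
the proof.
\end{proof}

\section{A degeneration of complete intersections}

In this section $R$ is a discrete valuation ring with fraction field $K$ of
characteristic $0$, perfect residue field $k$, and uniformizer $\varpi$.

\subsection{The limit motive}
Let $i$ and $j$ be the closed and the generic point of $\Spec R$, and put
$A=i^*j_*\one$. By absolute purity, $A=\one\op\one(-1)[-1]$, where the second
summand is given by the class $\{\varpi\}$. Since $\Sym^2(\one(-1)[-1])=0$, this is
the free commutative algebra on $\{\varpi\}$. Let $A\to\one$ be the augmentation
which kills $\{\varpi\}$. Following \cite{BGV}, we put
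$$
\Psi:\Un(\Spec R,\Spec K)\lra\DM(k),\qquad \Psi M=i^*j_*M\ot_A\one .
$$
This is an exact tensor functor, and $\Psi\LL=\LL$. The next result is the motivic
form of the Rapoport-Zink complex for two components.

\begin{prop}\label{RZ}
Let $f:\mathcal Y\to\Spec R$ be flat and projective, with $\mathcal Y$ regular and
generic fibre $Y$. Assume that the special fibre is a reduced divisor
$Y_0=Y_1+Y_2$, where $Y_1$ and $Y_2$ are nonsingular and meet transversally in $Z$.
Then $h(Y)$ is unipotent, and there are exact triangles
\begin{equation}\label{triangles}
\begin{gathered}
h(Y_0)\lra\Psi h(Y)\lra h(Z)\ot\LL[1],\\
h(Y_0)\lra h(Y_1)\op h(Y_2)\lra h(Z).
\end{gathered}
\end{equation}
\end{prop}
\begin{proof}
Near a point of $Z$, choose equations $x_1,x_2$ of $Y_1,Y_2$ with $x_1x_2=\varpi$.
They define a smooth morphism to $\Spec R[x_1,x_2]/(x_1x_2-\varpi)$. Outside $Z$
the morphism $f$ is smooth. So $f:(\mathcal Y,Y)\to(\Spec R,\Spec K)$ is good and
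$h(Y)$ is unipotent, by Lemma~\ref{good}.

Let $B$ be the restriction of $A_{\mathcal Y}$ to $Y_0$, and put
$\psi=B\ot_A\one$. By proper base change and the projection formula, $\Psi h(Y)$ is
the direct image of $\psi$. Outside $Z$ we have $B=A$, so the cone of $\one\to\psi$
is supported on $Z$.

Let $B_1$ be the direct image of $\one$ under
$\mathcal Y\setminus Y_1\to\mathcal Y$. We claim that the multiplication
$B_1|_Z\ot A\to B|_Z$ is an isomorphism. This is a local question. By absolute
purity, the target is locally a sum of four Tate objects, given by the classes
$$
1,\quad\{x_1\},\quad\{x_2\},\quad\{x_1\}\{x_2\}.
$$
The source has a similar basis $1$, $\{x_1\}$, $\{\varpi\}$, $\{x_1\}\{\varpi\}$.
The claim follows from $\{\varpi\}=\{x_1\}+\{x_2\}$ and $\{x_1\}^2=0$.

Hence $\psi|_Z\simeq B_1|_Z$, compatibly with the units. By absolute purity for
$Y_1\subset\mathcal Y$, the cone of $\one\to\psi$ is $\one_Z(-1)[-1]$. This gives
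the first triangle. The second is the Mayer-Vietoris triangle.
\end{proof}

\subsection{Construction}\label{constr}
Let $X\subset\PP^N_k$ be a nonsingular geometrically connected closed subvariety
of dimension $n\geq1$ and codimension $c\geq2$. Let $\mathcal P$ be the blow-up of
$\PP^N_R$ along $X$. It is regular, with generic fibre $\PP^N_K$. Its special fibre
is reduced and has two nonsingular components: the blow-up $P_1$ of $\PP^N_k$ along
$X$, and a $\PP^c$-bundle $P_2$ over $X$. They meet transversally in a
$\PP^{c-1}$-bundle $E$ over $X$.

Fix a closed embedding $\mathcal P\subset\PP^{N'}_R$. We call a sequence
$H_1,\dots,H_c$ of hypersurfaces in $\PP^{N'}_k$ \emph{admissible} if
\begin{itemize}
\item each partial intersection $H_1\cap\cdots\cap H_a$ cuts $P_1$, $P_2$ and $E$
in nonsingular subvarieties of codimension $a$, and
\item $P_2\cap H_1\cap\cdots\cap H_c$ is finite over $X$.
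\end{itemize}

\begin{lem}\label{adm}
Let $e>n$. Over $\bar k$, successively chosen general hypersurfaces of degree $e$
form an admissible sequence.
\end{lem}
\begin{proof}
The first condition is Bertini's theorem. For the second, let $G\subset P_2$ be a
closed subset whose fibres over $X$ have dimension $\leq s$, where $s\geq1$.
Containing a given irreducible subvariety of positive dimension imposes at least
$e+1$ linear conditions on forms of degree $e$. Since $e+1>\dim X$, a general
hypersurface contains no $s$-dimensional component of any fibre of $G$. So each
step lowers the bound on the fibre dimension by one.
\end{proof}

Given an admissible sequence, lift its equations to $R$ in any way, and let
$\mathcal Y\subset\mathcal P$ be their zero locus. At each point of its special
fibre, these equations and the equations of those $P_i$ which pass through the
point are part of a regular system of parameters of $\mathcal P$. Therefore
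$\mathcal Y$ satisfies the assumptions of Proposition~\ref{RZ}, with
$Y_i=P_i\cap\mathcal Y$ and $Z=E\cap\mathcal Y$. We have:
\begin{enumerate}
\item $Y$ is a nonsingular complete intersection of dimension $n$ in $\PP^N_K$;
\item $Z$ has dimension $n-1$;
\item $Y_2\to X$ is finite and surjective, so $h(X)$ is a direct summand of
$h(Y_2)$.
\end{enumerate}
The formation of $\mathcal P$ commutes with unramified extensions of $R$.

\section{Schur finiteness}

\begin{thm}\label{schur}
Assume Conjecture~\ref{Bei}. Then for any field $\Omega$, every object of
$\DM_c(\Omega)$ is Schur finite.
\end{thm}
\begin{proof}
By (M2), we may assume that $\Omega$ is algebraically closed and of finite
transcendence degree $d$ over the prime field. By (M3) and
Lemma~\ref{schurlem}~(2), it suffices to treat $h(X)$, where $X$ is a connected
nonsingular projective variety. Put $n=\dim X$.

\medskip
\noindent\emph{Characteristic $0$.} We use induction on $d$. Take $(S,U)$ and
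$g:\mathcal X\to U$ as in Proposition~\ref{unip}, and put $M=g_*\one$. Let
$i:D\to S$ be the complement of $j:U\to S$. It is empty if $d=0$.

The functor $i^*j_*$ is a tensor functor from $\Un(S,U)$ to the category of
$i^*A_S$-modules in $\DM(D)$. Both $M$ and its dual $M^\vee=M(n)[2n]$ lie in
$\Un(S,U)$. Therefore the module $i^*j_*M$ is dualizable, and hence compact. So it
lies in the thick subcategory generated by the free modules $i^*A_S\ot N$ with
$N\in\DM_c(D)$.

Since $\dim D<d$, every such $N$ is Schur finite, by the induction hypothesis and
Lemma~\ref{schurlem}~(3). Extension of scalars is a tensor functor. Thus $i^*j_*M$
is Schur finite \emph{as an $i^*A_S$-module}.

By Lemma~\ref{schurlem}~(1), we can choose a partition $\lambda$ of an integer $m$
such that $S_\lambda$ kills both this module and the super vector space $H^*(X)$.
Put $T=S_\lambda M$. Then
$$
i^*j_*(T\ot T^\vee)=S_\lambda(i^*j_*M)\ot_{i^*A_S}i^*j_*T^\vee=0,
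$$
that is, $j_!(T\ot T^\vee)\simeq j_*(T\ot T^\vee)$. Let $a:U\to\Spec\Qb$ be the
structure morphism. Since $S$ is projective, we obtain
$$
G:=a_!(T\ot T^\vee)\simeq a_*(T\ot T^\vee).
$$

Let $\mathcal X'$ be the $2m$-fold fibre product of $\mathcal X$ over $U$. It is a
nonsingular variety over $\Qb$. The motive $G$ is a direct summand both of
$h_c(\mathcal X')\ot\LL^{-nm}$ and of $h(\mathcal X')\ot\LL^{-nm}$. By (M3) it has
weights $\leq0$ and $\geq0$, so it is a Chow motive over $\Qb$. The $\ell$-adic
realization of $T$ vanishes on $U$, hence $H^*(G)=0$. Lemma~\ref{phantom} gives
$G=0$. Therefore
$$
\End(T)=\Hom(\one,a_*(T\ot T^\vee))=0.
$$
Thus $T=0$, and in particular $S_\lambda h(X)=0$.

\medskip
\noindent\emph{Characteristic $p$.} We use induction on $n$, the case $n=0$ being
clear. Apply \S\ref{constr} with $R$ the ring of Witt vectors of $\Omega$. By the
first part, $h(Y)$ is Schur finite, and hence so is $\Psi h(Y)$. By induction,
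$h(Z)$ is Schur finite. The triangles \eqref{triangles} now show that
$h(Y_1)\op h(Y_2)$ is Schur finite, and $h(X)$ is a direct summand of it.
\end{proof}

\begin{rem}\label{limit}
The partition $\lambda$ above depends on the boundary, and not only on the Betti
numbers of $X$. For this reason the proof does not show that complex Chow motives
are finite-dimensional. That would require control of the cancellations between
the boundary strata, which we do not have.
\end{rem}

\section{Motives over finite fields}

\subsection{}
Let $k=\FF_q$, and let $k_r$ be its extension of degree $r$. Every Chow motive $M$
over $k$ has a Frobenius endomorphism $F$, which commutes with all morphisms and
acts on $\LL$ by $q$ (\cite{So}). Suppose that $F$ is \emph{algebraic} on $M$, that
is, it satisfies a nonzero polynomial over $\Q$. Then there is a functorial finite
decomposition
$$
M=\bigoplus_\pi M_\pi ,
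$$
where $\pi$ runs over the monic irreducible polynomials in $\Q[t]$, and $\pi(F)$ is
nilpotent on $M_\pi$. We say that $\pi$, or a root of it, has \emph{weight} $j$ if
all its complex roots have absolute value $q^{j/2}$.

Let $u$ be an endomorphism of a finite-dimensional motive $M$. Its characteristic
polynomial on $H^*(M)$ has rational coefficients (\cite{KM}), and the value of this
polynomial at $u$ is nilpotent by (M4). This has two consequences.

First, $F$ is algebraic on $M$. If $h(X)$ is finite-dimensional, then
$h(X)=\bigoplus_{j=0}^{2\dim X}h^j(X)$, where $h^j(X)$ is the sum of the $h(X)_\pi$
of weight $j$. Its cohomology is $H^j(X)$.

Second, $u$ is invertible as soon as it is bijective on cohomology. Therefore:

\begin{lem}\label{iso}
Let $M$ and $M'$ be finite-dimensional motives over $k$ which are isomorphic. Then
every morphism $M\to M'$ which is bijective on cohomology is an isomorphism.\qed
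\end{lem}

\begin{thm}\label{finite}
Assume Conjecture~\ref{Bei}. Let $X$ be a nonsingular projective variety of pure
dimension $n$ over a finite field $k$, and let $\eta$ be an ample class. Then:
\begin{enumerate}
\item $h(X)$ is finite-dimensional.
\item For $j\leq n$, the map $\eta^{n-j}:h^j(X)\ot\LL^{n-j}\to h^{2n-j}(X)$ is an
isomorphism of Chow motives.
\end{enumerate}
\end{thm}

On cohomology, (2) gives the Lefschetz standard conjecture for $X$.

\subsection{Avoiding an eigenvalue}
Let $Z'\subset\PP^{N'}_k$ be a nonsingular projective geometrically connected
variety of dimension $n\geq2$, and let $e\geq2$. Deligne's gcd theorem
(\cite{De1} Th\'eor\`eme~4.5.1) says the following. Take a Lefschetz pencil
$(Z_x)$ of sections of $Z'$ of degree $e$, defined over $k$, and sufficiently
general if the characteristic is $2$. Suppose that $\prod(1-\alpha_i^rt)$ divides
$\det(1-F_xt\mid H^{n-1}(Z_x))$ for all $r$ and all nonsingular members $Z_x$
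defined over $k_r$. Here $F_x$ is the Frobenius relative to $k_r$. Then
$\prod(1-\alpha_it)$ divides $\det(1-Ft\mid H^{n-1}(Z'))$.

Let $\mathcal H$ be the variety of hypersurfaces of degree $e$ transversal to $Z'$.
For a closed point $x$ of $\mathcal H$, put
$$
V_x=\Coker\bigl(H^{n-1}(Z')\hookrightarrow H^{n-1}(Z_x)\bigr).
$$

\begin{lem}\label{gcd}
Let $\alpha\in\Qb_\ell^{\,*}$. The closed points $x$ such that $\alpha^{\deg x}$ is
not an eigenvalue of $F_x$ on $V_x$ are Zariski dense in $\mathcal H$.
\end{lem}
\begin{proof}
The eigenvalues are $\ell$-adic units, so we may assume that $\alpha$ is a unit.
Let $\chi$ be the character of $\pi_1(\mathcal H)$ with
$\chi(F_x)=\alpha^{\deg x}$. The spaces $V_x$ come from a continuous representation
$V$ of this group.

Suppose that the assertion is false. Then the continuous function
$\gamma\mapsto\det(\chi(\gamma)-\gamma\mid V)$ vanishes at the Frobenius elements
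of a dense open subset of $\mathcal H$. By the Chebotarev theorem it vanishes
identically.

Choose a pencil as in Deligne's theorem over some extension $k_s$. The polynomial
$$
(1-\alpha^st)\det(1-F^st\mid H^{n-1}(Z'))
$$
satisfies the hypothesis of that theorem. So it divides its own second factor,
which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{finite}}
We use induction on $n$. The theorem is known for $n\leq1$, so let $n\geq2$. Both
assertions can be checked after a finite extension of $k$, and we may assume that
$X$ is geometrically connected.

Choose a discrete valuation ring $R$ with residue field $k$ whose fraction field
$K$ is a \emph{number field}. When we pass to $k_r$, we replace $R$ by an
unramified extension of the same kind. By Lemma~\ref{adm}, after enlarging $k$
there is an admissible sequence. We first study the degeneration $\mathcal Y$
attached to an arbitrary admissible sequence. Put
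$$
W=Y_1\sqcup Y_2,\qquad W'=(Z\times\PP^1)\sqcup\PP^n,\qquad
V=\Coker\bigl(H^{n-1}(E)\to H^{n-1}(Z)\bigr).
$$
The theorem holds for $Z$ by induction. Hence $h(W')$ is finite-dimensional, and
\begin{equation}\label{HLW}
h^j(W')\ot\LL^{n-j}\simeq h^{2n-j}(W')\qquad(j\leq n).
\end{equation}

\begin{prop}\label{key}
The endomorphism $F$ is algebraic on $h(W)$, and every $\pi$ with $h(W)_\pi\neq0$
has a weight. Moreover:
\begin{enumerate}
\item If $\pi$ has weight $n$, then $h(W)_\pi$ is finite-dimensional.
\item Suppose that $\pi$ has weight $\neq n$, and that for no eigenvalue $\beta$ of
$F$ on $V$ is $\beta$ or $q^n/\beta$ a root of $\pi$. Then
$h(W)_\pi\simeq h(W')_\pi$.
\end{enumerate}
\end{prop}
\begin{proof}
The powers of the hyperplane class give $h(Y)=h(\PP^n)\op M$, where $H^*(M)$ is
concentrated in degree $n$. Put $b=\dim H^n(M)$. By Lemma~\ref{phantom},
$\Lambda^{b+1}M=0$ if $n$ is even, and $\Sym^{b+1}M=0$ if $n$ is odd.

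Put $C=w\Psi M\in K^b(\CM(k))$. Since $w\Psi$ is an exact tensor functor,
\begin{equation}\label{even}
\Lambda^{b+1}(C[n])=0,\qquad\dim C[n]=b.
\end{equation}
The complex $C$ is the cone of a map $h(\PP^n)\to w\Psi h(Y)$. By
\eqref{triangles} we can represent it as
$$
h(Z)\ot\LL\op h(\PP^n)\overset{d^{-1}}{\lra}h(W)\overset{d^0}{\lra}h(Z)
$$
in degrees $-1,0,1$. Thus $C^0=h(W)$ and $C^{-1}\op C^1\simeq h(W')$. We will not
need to know the differentials.

The Frobenius acts termwise on $C$. Let $\Phi$ be the polynomial given by
Lemma~\ref{CHam}~(2) for its action on $C[n]$. Then $\Phi(F)$ is homotopic to zero
on $C$. The power sums show that the roots of $\Phi$, counted with multiplicity,
are the eigenvalues of the virtual representation
$$
\sum_j(-1)^{n+j}v_j,\qquad v_j=[H^j(W)]-[H^j(W')].
$$

Let us compute $v_j$ for $j\neq n$. The blow-up and projective bundle formulas give
$$
[H^j(P_1)]+[H^j(P_2)]=[H^j(E)]+[H^{j-2}(E)(-1)]+[H^j(\PP^N)].
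$$
By the weak Lefschetz theorem, $v_j=0$ for $j\leq n-2$, and $v_{n-1}=-[V]$. By
Poincar\'e duality, $v_{2n-j}=v_j^\vee(-n)$. Hence every root of $\Phi$ either has
weight $n$, or is of the form $\beta$ or $q^n/\beta$ for an eigenvalue $\beta$ on
$V$.

The homotopy shows that the endomorphism $\Phi(F)$ of $h(W)$ factors through
$h(W')$. Let $\Phi'$ be the minimal polynomial of $F$ on $h(W')$. Then
$(\Phi\Phi')(F)=0$ on $h(W)$. This proves the first assertion, and gives a
decomposition $C=\bigoplus C_\pi$.

\medskip
\noindent\emph{Proof of} (2). The assumption implies that $\pi$ does not divide
$\Phi$. So $\Phi(F)$ is an automorphism of $C_\pi$, and it is also homotopic to
zero. Thus $C_\pi$ is contractible, and $C^0_\pi\simeq C^{-1}_\pi\op C^1_\pi$.

\medskip
\noindent\emph{Proof of} (1). Let $\bar C_\pi$ be the image of $C_\pi$ in complexes
of numerical motives. By (M5) it is homotopy equivalent to the sum of its shifted
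cohomology objects $\bar N^a[-a]$.

Let $a=\pm1$. Then $\bar N^a$ is a summand of the numerical motive of $h(W')_\pi$.
By (M4) it lifts to a summand $N^a$ of $h(W')_\pi$, whose cohomology is
concentrated in degree $n$. The summand $\bar N^a[n-a]$ of $\bar C[n]$ has
dimension
$$
(-1)^{n-a}(-1)^n\dim H^n(N^a)=-\dim H^n(N^a).
$$
By \eqref{even} and Lemma~\ref{CHam}~(1), this number is $\geq0$. Hence $N^a=0$.

So, modulo numerical equivalence, $d^{-1}_\pi$ has a left inverse and $d^0_\pi$ has
a right inverse. Since $C^{\pm1}_\pi$ are finite-dimensional, the same holds in
$\CM(k)$ by (M4). It follows that
$$
h(W)_\pi\simeq h(W')_\pi\op N^0,
$$
where $N^0$ is a Chow motive homotopy equivalent to $C_\pi$. By \eqref{even}, $N^0$
is killed by $\Lambda^{b+1}$ or by $\Sym^{b+1}$. This completes the proof.
\end{proof}

We return to $X$. Since $h(X)$ is a summand of $h(W)$, we have a finite
decomposition $h(X)=\bigoplus h(X)_\pi$, each $\pi$ has a weight, and the terms of
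weight $n$ are finite-dimensional.

The other terms are treated with a degeneration which depends on the term. Let
$\pi$ have weight $j<n$, let $\alpha$ be a root of $\pi$, and let $\pi'$ be the
minimal polynomial of $q^{n-j}\alpha$. Since $q^j/\alpha$ is a root of $\pi$, the
number $q^n/\alpha$ is a root of $\pi'$. Every irreducible polynomial of weight
$>n$ is of the form $\pi'$. So it remains to prove that $h(X)_\pi$ and
$h(X)_{\pi'}$ are finite-dimensional, and that
\begin{equation}\label{goal}
\eta^{n-j}:h(X)_\pi\ot\LL^{n-j}\lra h(X)_{\pi'}
\end{equation}
is an isomorphism.

Keep $H_1,\dots,H_{c-1}$, and put $Z'=E\cap H_1\cap\cdots\cap H_{c-1}$. This variety
has dimension $n$, and $H^{n-1}(Z')=H^{n-1}(E)$. The hypersurfaces $H_c$ of degree
$e$ which complete the sequence to an admissible one form a dense open subset of
$\mathcal H$. By Lemma~\ref{gcd}, we can choose $H_c$ over some $k_r$ such that
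$\alpha^r$ is not an eigenvalue of the Frobenius on $V$. From now on, $W$ and $W'$
are the varieties over $k_r$ attached to this choice.

Let $\pi_r$ and $\pi'_r$ be the minimal polynomials of $\alpha^r$ and
$(q^n/\alpha)^r$. The characteristic polynomial of the Frobenius on $V$ has rational
coefficients, and its roots have weight $n-1$. Hence both $\pi_r$ and $\pi'_r$
satisfy the assumption of Proposition~\ref{key}~(2) over $k_r$. In particular
$h(W)_{\pi_r}$ and $h(W)_{\pi'_r}$ are finite-dimensional. They contain the base
changes of $h(X)_\pi$ and $h(X)_{\pi'}$ as summands. This proves
Theorem~\ref{finite}~(1).

By Proposition~\ref{key}~(2) and \eqref{HLW}, we also have
$$
h(W)_{\pi_r}\ot\LL^{n-j}\simeq h(W')_{\pi_r}\ot\LL^{n-j}\simeq h(W')_{\pi'_r}
\simeq h(W)_{\pi'_r}.
$$
The morphism $\varphi:Y_2\to X_{k_r}$ is finite, so there is an ample class $\eta_W$
on $W$ which restricts to $\varphi^*\eta$ on $Y_2$. By the hard Lefschetz theorem
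(\cite{De1} Th\'eor\`eme~4.1.1) and Lemma~\ref{iso}, the map
$$
\eta_W^{n-j}:h(W)_{\pi_r}\ot\LL^{n-j}\lra h(W)_{\pi'_r}
$$
is an isomorphism. By the projection formula, $\varphi^*$ and
$\varphi_*/\deg\varphi$ exhibit the corresponding map for $X_{k_r}$ as a direct
summand of this one. The base change of \eqref{goal} is in turn a direct summand of
the map for $X_{k_r}$. Hence \eqref{goal} is an isomorphism, and
Theorem~\ref{finite} is proved.\qed

\subsection{Proof of Corollary~\ref{intro3}}\label{appl}
We assume Conjecture~\ref{Bei} throughout.

\begin{lem}\label{onecycles}
Let $\mathcal X$ be a nonsingular connected variety of dimension $m\geq2$ over a
finite field. Then the cycle map
$\CH_1(\mathcal X)\to H^{2m-2}(\mathcal X)(m-1)$ is injective.
\end{lem}
\begin{proof}
First let $\mathcal X$ be projective. Since $F$ acts on $\LL^r$ by $q^r$, we have
$\CH^r(\mathcal X)=\Hom(\LL^r,h^{2r}(\mathcal X))$. By Theorem~\ref{finite}~(2),
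every one-cycle is of the form $\eta^{m-2}\delta$ for a divisor class $\delta$. If it
is numerically trivial, then $\eta^{m-1}\delta$ and $\eta^{m-2}\delta^2$ have degree
$0$, so $\delta$ is numerically trivial by the Hodge index theorem. Over a finite
field this means $\delta=0$. Thus rational and numerical equivalence agree for
one-cycles.

In general, pull-back by an alteration is injective on Chow groups. By \cite{dJ1} we
may therefore assume that $\mathcal X$ is open in a nonsingular projective variety
$\bar{\mathcal X}$. Let $D$ be the complement, and choose a surjection
$\widetilde D\to D$ from a nonsingular projective variety.

Let $z$ be a one-cycle on $\bar{\mathcal X}$ whose class vanishes on $\mathcal X$.
Its homology class comes from $H_2(D)$, and hence from $H_2(\widetilde D)$ by the
theory of weights (\cite{De1}; \cite{Ja2} \S7). Numerical and homological
equivalence agree for divisors. So $z$ is orthogonal to every divisor class whose
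pull-back to $\widetilde D$ is numerically trivial. By duality between the numerical
groups of divisors and of one-cycles, $z$ is numerically equivalent to a cycle coming
from $\widetilde D$. By the first part it is rationally equivalent to that cycle, so
it vanishes on $\mathcal X$.
\end{proof}

\noindent(1). We may assume $n=\dim X\geq1$. Let $z$ be a zero-cycle of degree $0$ in
the kernel. Spread $X$ to a smooth projective family $g:\mathcal X\to U$ over an
affine curve over a finite field $k$, and $z$ to a one-cycle on $\mathcal X$. Since $U$
is affine, there is an exact sequence
$$
0\to H^1(U_{\bar k},R^{2n-1}g_*\Q_\ell(n))\to H^{2n}(\mathcal X)(n)\to
H^0(U_{\bar k},R^{2n}g_*\Q_\ell(n))\to0 .
$$
The class of $z$ maps to its degree on the right, so it lies in the left term. There
it is the Kummer class of the Albanese image of $z$ (cf.\ \cite{Ja2} \S9), which is
zero. Hence $z=0$ by Lemma~\ref{onecycles}.

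\medskip
\noindent(2). Let $X$ be a nonsingular projective variety of dimension $n$ over
$\FF_q$. We may assume that it is geometrically connected. The Frobenius acts on the
motivic cohomology group $H^i(X,\Q(r))$ by $q^r$ (\cite{So}, \cite{Ge}). Therefore
$$
H^i(X,\Q(r))=\Hom(\one,h^{2r}(X)(r)[i]).
$$
This group vanishes for $r>n$. For $r=n$ it vanishes unless $i=2n$, because
$h^{2n}(X)=\LL^n$ by (M4). For $r\leq1$ it vanishes unless $i=2r$, by the known
description of motivic cohomology in weights $0$ and $1$. For $n=2$ these cases cover
all $r$. Since $K_m(X)\ot\Q=\bigoplus_rH^{2r-m}(X,\Q(r))$, the assertion follows.

\medskip
\noindent(3). We claim that the higher Chow groups $\CH_s(X,m)$ vanish for all $s<0$,
all $m$, and all varieties $X$ over $\FF_p$. For nonsingular projective $X$ this is
the case $r>n$ above.

In general we use induction on $\dim X$. By localization and the induction hypothesis,
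these groups do not change when $X$ is replaced by a dense open subset. So we may
assume that $X$ is integral, and by \cite{dJ1} that it has a finite flat cover which is
open in a nonsingular projective variety. The claim follows by a transfer argument.

To prove (3), we may assume that $K$ is finitely generated. Then
$K^M_r(K)\ot\Q=\CH^r(\Spec K,r)$ is the colimit of the groups $\CH_{d-r}(X,r)$, where
$X$ runs over the nonsingular models of $K$. It vanishes for $r>d$.\qed

\end{document}
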